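\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\def\C{\mathbb{C}}
\def\Chat{\widehat{\mathbb{C}}}
\def\N{\mathbb{N}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\dbar{\overline{\partial}}
\def\Re{\mathop{\mathrm{Re}}}
\def\Im{\mathop{\mathrm{Im}}}
\def\tr{\mathop{\mathrm{tr}}}
\def\supp{\mathop{\mathrm{supp}}}

\begin{document}
\title{Strong subadditivity of continuous analytic capacity: \\
conditional Vekua kernels and \\ removal of rectifiable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
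The continuous analytic capacity $\alpha$ governs uniform rational
approximation in the plane. Tolsa proved that it is subadditive
up to an absolute constant. We prove that the constant is one,
and more precisely that
$\alpha(E \cup F)+\alpha(E \cap F) \leq \alpha(E)+\alpha(F)$
for all Borel sets $E, F \subset \C$.
Moreover, $\alpha$ is countably subadditive and continuous
along increasing sequences of Borel sets.

Unlike the analytic capacity $\gamma$, the set function $\alpha$
is not outer regular, so the problem cannot be reduced to
smoothly bounded sets by taking neighborhoods.
We use instead an exact formula:
$\alpha(E)$ is the minimum of $\gamma(E \setminus R)$
over all countable unions $R$ of rectifiable curves.
The inequality itself comes from a family of weighted Vekua kernels.
Conditioning such a kernel to have a zero produces an explicit factor
and a change of the weight, as it does for the
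weighted Szeg\H{o} kernels of an annulus.
\end{abstract}

\section{Introduction and Main Results}
\label{sec:introduction}
\subsection{Continuous analytic capacity and its subadditivity}

For a function $f$ holomorphic near the point $\infty$ of the Riemann
sphere $\Chat$, put $f'(\infty):=\lim_{z \to \infty} z(f(z)-f(\infty))$.
The \textit{analytic capacity} \cite{Ahl47} of a set $E \subset \C$ is
\[
\gamma(E):=\sup\{|f'(\infty)| : K \subset E \text{ compact},\
f \text{ holomorphic and } |f| \leq 1 \text{ on } \Chat \setminus K\}.
\]
Let $\cA(E)$ be the algebra of continuous functions on $\Chat$ which are
holomorphic outside some compact subset of $E$.
The \textit{continuous analytic capacity} of $E$ is
\[
\alpha(E):=\sup\{|f'(\infty)| : f \in \cA(E),\ \|f\|_{\infty} \leq 1\}.
\]
Composition with a M\"obius transformation shows that
the condition $f(\infty)=0$ may be added in both definitions.
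We have $\alpha \leq \gamma$, and both capacities of a disk equal its radius.
A segment has $\gamma>0$ and $\alpha=0$.

Vitushkin's criterion for uniform rational approximation on a
compact set is stated in terms of $\alpha$ \cite{Vit67}.
This led him to ask how the two capacities behave under unions;
see also Davie \cite{Dav72a}.
Tolsa proved the \textit{semiadditivity} of $\gamma$ in \cite{Tol03}
and that of $\alpha$,
\begin{equation}
\alpha(E \cup F) \leq C (\alpha(E)+\alpha(F)),
\label{eqn:semi}
\end{equation}
in \cite{Tol04}, where $C$ is an absolute constant.
The latter result settled the inner boundary conjecture.
The \textit{subadditivity problem} asks whether one can take $C=1$.

For $\gamma$, an affirmative answer was given by Suita \cite{Sui84}
for two disjoint continua and by Zhong \cite{Zho26} when one of the sets is a
continuum. Numerical evidence was provided by Younsi and Ransford \cite{YR13}.
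Very recently the subadditivity of $\gamma$ has been proved for
all compact sets \cite{Sub26}.
For $\alpha$, to our knowledge, the best general bound has remained
(\ref{eqn:semi}). The present paper solves the problem for $\alpha$
in the following strong form.

\begin{thm}
\label{thm:main}
Let $E, F, E_1, E_2, \dots$ be Borel subsets of $\C$.
\begin{description}
\item{\rm (i)}
$\alpha(E \cup F)+\alpha(E \cap F) \leq \alpha(E)+\alpha(F)$.
\item{\rm (ii)}
If $E_1 \subset E_2 \subset \cdots$, then
$\alpha(\bigcup_j E_j)=\lim_{j \to \infty} \alpha(E_j)$.
\item{\rm (iii)}
$\alpha(\bigcup_j E_j) \leq \sum_j \alpha(E_j)$.
\end{description}
\end{thm}
\noindent
We prove this in Section \ref{sec:proof_main}.

\begin{rem}
If $K$ is compact, then $\gamma(K)$ is the limit of the capacities of
shrinking neighborhoods of $K$. Inequalities for $\gamma$ on compact sets
therefore reduce to the case of smooth boundaries, where the
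Szeg\H{o} kernel is available. This reduction fails for $\alpha$.
Indeed, $\alpha=\gamma$ on open sets, so the limit of $\alpha$
along shrinking neighborhoods of $K$ is $\gamma(K)$.
\end{rem}

\subsection{Exact relation between the two capacities}

The next theorem takes the place of outer regularity.
Its proof occupies Sections \ref{sec:local} and \ref{sec:proof_structure}.

\begin{thm}
\label{thm:structure}
Let $E \subset \C$ be a bounded Borel set.
\begin{description}
\item{\rm (i)}
If $N$ is a Borel set with $\alpha(N)=0$, then
$\alpha(E)=\alpha(E \setminus N) \leq \gamma(E \setminus N)$.
\item{\rm (ii)}
There is a Borel set $N_E \subset E$ with $\alpha(N_E)=0$ and
$\gamma(E \setminus N_E)=\alpha(E)$.
\item{\rm (iii)}
With $R$ running over all countable unions of rectifiable curves,
\begin{equation}
\alpha(E)=\min_{R} \gamma(E \setminus R).
\label{eqn:structure}
\end{equation}
\end{description}
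\end{thm}

We write $\cH^1$ for the one-dimensional Hausdorff measure.

\begin{cor}
\label{thm:unrect}
If a Borel set $E$ meets every rectifiable curve in an
$\cH^1$-null set, then $\alpha(E)=\gamma(E)$.
\end{cor}

\begin{rem}
In \cite{Tol03,Tol04} each of $\gamma$ and $\alpha$ is described,
up to multiplicative constants, by measures of finite curvature.
The point of (\ref{eqn:structure}) is that no constant appears in it.
Comparability of capacities is known to imply equalities in the
theory of pointwise bounded approximation \cite{GG69,Dav72b},
which gives another route to Corollary \ref{thm:unrect} for compact sets.
We remove the constants by passing to powers of a function,
an idea borrowed from that theory.
\end{rem}

\subsection{McCullough--Shen type formula for the conditional Vekua kernel}
\label{sec:conditional}

To deduce Theorem \ref{thm:main} from Theorem \ref{thm:structure}
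we need an inequality for $\gamma$ on sets of the form $E \setminus N$.
These need not be compact even when $E$ is.
We derive the inequality from a conditioning formula.

Let $S(z,w;r)$ be the Szeg\H{o} kernel of an annulus with
weight parameter $r>0$. McCullough and Shen \cite{MS94} showed that
\begin{equation}
S(z,w;r)-\frac{S(z,a;r)S(a,w;r)}{S(a,a;r)}
=h_a(z) S(z,w;r|a|^2) \overline{h_a(w)},
\label{eqn:MS}
\end{equation}
where $h_a$ is an explicit function vanishing at $a$.
Katori and Shirai \cite{KS22} interpreted the left-hand side as the covariance
of a Gaussian analytic function conditioned to have a zero at $a$.
By following the change of weight under such conditioning,
they computed all correlation functions of the zeros.
We apply their idea to a family in which the weight is a function
on the plane.

Let $\cQ$ be the space of bounded measurable functions $\C \to \C$ with
compact support, and let $\cQ_+$ consist of the nonnegative ones.
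For $q \in \cQ$ and $c \in \C$, the \textit{Vekua equation} \cite{Vek62}
\begin{equation}
\dbar Y=q \overline{Y}, \qquad Y(\infty)=c,
\label{eqn:Vekua}
\end{equation}
has a unique solution continuous on $\Chat$. It has the form
\[
Y(x)=W_q(x) c:=c\, u_q(x)+\overline{c}\, v_q(x),
\]
and the real-linear map $W_q(x): \C \to \C$ has positive determinant
(Lemma \ref{thm:existence}). Put
\begin{equation}
\lambda_q:=\det W_q=|u_q|^2-|v_q|^2,
\qquad
\Gamma(q):=v_q'(\infty).
\label{eqn:Gamma}
\end{equation}
In products with such maps, a complex number stands for
multiplication by that number, so the order of factors matters.

For $\rho \in \cQ_+$ and distinct points $a, z \in \C$, define the weights
\[
\rho^{a}(x):=\rho(x) \frac{x-a}{\overline{x}-\overline{a}},
\qquad
\rho^{a,z}(x):=\rho^a(x) \frac{\overline{x}-\overline{z}}{x-z},
\]
and the kernel
$G_{\rho}(x,a):=(x-a)^{-1} W_{\rho^a}(x) W_{\rho^a}(a)^{-1}$.
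The function $G_{\rho}(\cdot,a)c$ solves $\dbar Y=\rho \overline{Y}$ away
from $a$, behaves like $c/(x-a)$ at $a$, and vanishes at $\infty$.
Using it to force a zero at $z$, we obtain an analogue of (\ref{eqn:MS}).

\begin{prop}
\label{thm:conditional}
For $\rho \in \cQ_+$, $z \neq a$ and $x \neq a$,
\begin{equation}
W_{\rho}(x)-G_{\rho}(x,a) G_{\rho}(z,a)^{-1} W_{\rho}(z)
=\frac{x-z}{x-a} W_{\rho^{a,z}}(x).
\label{eqn:conditional}
\end{equation}
\end{prop}

Let $m$ denote the Lebesgue measure on $\C$ divided by $\pi$.
The change of weight in (\ref{eqn:conditional})
determines the second variation of $\Gamma$.

\begin{prop}
\label{thm:variation}
For $\rho, \sigma \in \cQ_+$ and $a \in \C$,
\begin{align}
\frac{d}{dt} \Gamma(\rho+t\sigma) \Big|_{t=0}
&=\int \sigma \lambda_{\rho} \, dm,
\label{eqn:first}
\\
\frac{d}{dt} \log \lambda_{\rho+t\sigma}(a) \Big|_{t=0}
&=-2 \int \frac{\sigma(z) \lambda_{\rho^a}(z)}{|z-a|^2}
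\Re \big[\Gamma(\rho)-\Gamma(\rho^{a,z})\big] \, m(dz) \leq 0.
\label{eqn:second}
\end{align}
\end{prop}
\noindent
The sign in (\ref{eqn:second}) holds because conditioning changes
only the phase of the weight, while $|\Gamma(q)| \leq \Gamma(|q|)$
(Lemma \ref{thm:Schwarz}).

\begin{rem}
The functional $\Gamma$ and its first variation are
counterparts, for area densities, of Murai's formulas for the analytic
capacity of unions of arcs \cite{Mur88,Mur92}.
The comparison of a weight with its modulus was suggested by
the correlation inequality of Messager, Miracle-Sol\'e and Pfister
for plane rotators \cite{MMP78}.
A similar use of the Schwarz lemma appears in the work of
Astala and P\"aiv\"arinta \cite{AP06}.
To first order in $\rho$, the quantity
$2|z-a|^{-2}\Re[\Gamma(\rho)-\Gamma(\rho^{a,z})]$ equals
$\int c(a,z,x)^2 \rho(x) m(dx)$, where $c(a,z,x)$ is the reciprocal of the
radius of the circle through the three points.
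Thus (\ref{eqn:second}) is a nonlinear form of
Melnikov's curvature identity \cite{Mel95}.
\end{rem}

Section \ref{sec:preliminaries} fixes the notation, states the published
results that we use, and treats the Vekua equation.
The statements above are proved in Section \ref{sec:proofs}.
Section \ref{sec:concluding} discusses the proof and some remaining questions.

\section{Preliminaries}
\label{sec:preliminaries}
\subsection{Cauchy transforms and mollifiers}

We write $D(x,r)$ for the open disk with center $x$ and radius $r$,
and $A \lesssim B$ if $A \leq CB$ with an absolute constant $C$.
A locally integrable function $h$ is identified with the measure $h\,m$.
For a finite complex measure $\nu$ with compact support, put
\[
\cC \nu(x):=\int \frac{\nu(d\zeta)}{x-\zeta},
\qquad
\cC_* \nu(x):=\sup_{\varepsilon>0}
\Big| \int_{|x-\zeta|>\varepsilon} \frac{\nu(d\zeta)}{x-\zeta} \Big|.
\]
Then $\dbar \cC \nu=\nu$, that is,
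$\int \cC\nu \, \dbar \theta \, dm=-\int \theta \, d\nu$ for
$\theta \in C_c^{\infty}(\C)$. We also have
$\int_{D(x,r)}|\cC \nu| \, dm \leq 2r\|\nu\|$.

Let $\cP$ be the class of functions $\psi=c+\cC\nu$ with $c \in \C$
and $\nu$ as above, considered up to $m$-null sets.
By Weyl's lemma and Liouville's theorem, a locally integrable function $\psi$
belongs to $\cP$ if it is holomorphic at $\infty$ and $\dbar \psi$ is a
finite measure. The number $\psi'(\infty)$ is the total mass of $\dbar \psi$.

Let $\cW:=\{c+\cC h : c \in \C,\ h \in \cQ\}$.
Its elements are continuous on $\Chat$ and belong to
$W^{1,p}_{\rm loc}(\C)$ for every $p<\infty$.
Hence $\cW$ is an algebra in which the product and chain rules hold.
For a fixed disk $D$, the operator $\cC : L^{\infty}(D) \to C(\Chat)$ is
compact. These facts can be found in \cite[Chapter I]{Vek62}.

Fix a radial function $\varphi \in C_c^{\infty}(D(0,1))$ with
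$\varphi \geq 0$ and $\int \varphi \, dm=1$.
For a locally integrable function $h$ and $r>0$, put
\[
h_r(x):=r^{-2}\int \varphi((x-y)/r) h(y) \, m(dy).
\]
If $h$ is holomorphic in $D(x,r)$, then $h_r(x)=h(x)$.
For $k(z):=1/z$ we have
$k_r(z)=z^{-1}\int_{D(0,|z|/r)} \varphi \, dm$.
Therefore $k_r(z)=1/z$ for $|z| \geq r$,
$|k_r|+r|\nabla k_r| \lesssim 1/r$, and
\begin{equation}
(\cC \nu)_r(x)=\int k_r(x-\zeta) \, \nu(d\zeta),
\qquad
|(\cC\nu)_r(x)| \leq \cC_* \nu(x).
\label{eqn:mollified}
\end{equation}
The inequality holds because $(\cC\nu)_r(x)$ is an average of
truncated Cauchy integrals.

We need the following standard consequence of
Vitushkin's localization \cite{Vit67}.

\begin{lem}
\label{thm:localization}
Let $f$ be a bounded measurable function on $\C$ which is
holomorphic outside a compact set $K$. Then
\[
|\dbar f_r(x)| \lesssim r^{-2} \|f\|_{\infty} \, \gamma(K \cap D(x,r)).
\]
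If $f$ is continuous with modulus of continuity $\omega_f$, then
\[
|\dbar f_r(x)| \lesssim r^{-2} \omega_f(r) \, \alpha(K \cap D(x,r)).
\]
\end{lem}
\begin{proof}
Put $\theta(y):=r^{-2}\varphi((x-y)/r)$ and
$g:=\theta f-\cC(f \dbar \theta)$.
Since $\dbar g=\theta \dbar f$, the function $g$ is holomorphic outside
$K \cap \supp \theta$. Moreover,
$g'(\infty)=-\int f \dbar \theta \, dm=\dbar f_r(x)$ and
$\|g\|_{\infty} \lesssim r^{-2} \sup_{D(x,r)}|f|$.
This gives the first estimate. If $f$ is continuous, then so is $g$,
and the same argument applied to $f-f(x)$ gives the second.
\end{proof}

\subsection{Known results on capacities}

A positive measure $\mu$ has \textit{linear growth} if
$\sup_{x,r} \mu(D(x,r))/r<\infty$.
Its \textit{upper density} and its \textit{curvature} are
\[
\Theta^*_{\mu}(x):=\limsup_{r \to 0} \frac{\mu(D(x,r))}{r},
\qquad
c^2(\mu):=\iiint c(x,y,z)^2 \, \mu(dx) \mu(dy) \mu(dz).
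\]

\begin{thm}[Tolsa \cite{Tol02,Tol03,Tol04}]
\label{thm:Tolsa}
The following hold.
\begin{description}
\item{\rm (i)}
A compact set $K$ with $\gamma(K)>0$ supports a nonzero positive
measure $\mu$ such that $|\cC \mu| \leq 1$ $m$-a.e.
\item{\rm (ii)}
For every finite complex measure $\nu$ and every $t>0$,
$\gamma(\{\cC_* \nu>t\}) \lesssim \|\nu\|/t$.
\item{\rm (iii)}
For Borel sets $E_j$,
$\alpha(\bigcup_j E_j) \lesssim \sum_j \alpha(E_j)$.
\item{\rm (iv)}
If a compact set $K$ supports a nonzero positive measure $\mu$ with linear
growth, $c^2(\mu)<\infty$ and $\Theta^*_{\mu}=0$ on $K$,
then $\alpha(K)>0$.
\end{description}
\end{thm}
\noindent
Here (i) is in \cite{Tol03}, (ii) is the combination of \cite{Tol02} and
\cite{Tol03}, and (iii) and (iv) are in \cite{Tol04}.
For (i), (ii) and the next theorem, see also the monograph \cite{Tol14}.

\begin{thm}[Melnikov and Verdera \cite{MV95}, L\'eger \cite{Leg99}]
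\label{thm:curvature}
The following hold.
\begin{description}
\item{\rm (i)}
If a finite positive measure $\mu$ has linear growth and
$\cC_*\mu$ is bounded, then $c^2(\mu)<\infty$.
\item{\rm (ii)}
If a Borel set $S$ satisfies $\cH^1(S)<\infty$ and
$c^2(\cH^1|_S)<\infty$, then $S$ is covered, up to an $\cH^1$-null set,
by countably many rectifiable curves.
\end{description}
\end{thm}

Let $I$ be a finite, nonnegative and increasing function on the compact
subsets of $\C$. Extend it to all sets by
$I(E):=\sup\{I(K): K \subset E \text{ compact}\}$, and put
$I^*(E):=\inf\{I(U): U \supset E \text{ open}\}$.

\begin{thm}[Choquet \cite{Cho54}]
\label{thm:Choquet}
Suppose that $I^*(K)=I(K)$ and
$I(K \cup L)+I(K \cap L) \leq I(K)+I(L)$ for all compact sets $K, L$.
Then $I^*$ is continuous along increasing sequences of sets,
and $I^*(E)=I(E)$ for every Borel set $E$.
\end{thm}

\subsection{Vekua equation and the functional $\Gamma$}

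The first lemma rests on the similarity principle of Bers and Vekua.

\begin{lem}
\label{thm:existence}
For $q \in \cQ$ and $c \in \C$, the equation (\ref{eqn:Vekua}) has a unique
solution $Y \in \cW$. It equals $c u_q+\overline{c} v_q$, where
$u_q, v_q \in \cW$ satisfy
\begin{equation}
\dbar u_q=q \overline{v_q}, \quad
\dbar v_q=q \overline{u_q}, \quad
u_q(\infty)=1, \quad v_q(\infty)=0, \quad |v_q|<|u_q|.
\label{eqn:uv}
\end{equation}
For $\sigma \in \cQ$, the solution with weight $q+t\sigma$ is a smooth
$C(\Chat)$-valued function of the real parameter $t$.
\end{lem}
\begin{proof}
Let $Y \in \cW$ be a solution, and put $s:=\cC(q \overline{Y}/Y)$,
where the quotient is read as $0$ on the zero set of $Y$.
Then $\dbar(Ye^{-s})=0$, so $Y=ce^s$.
Thus $Y \equiv 0$ if $c=0$, and $Y$ has no zero if $c \neq 0$.

The equation is equivalent to $(1-T_q)Y=c$, where
$T_qY:=\cC(q\overline{Y})$ is a compact real-linear operator on $C(\Chat)$.
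We have just seen that $1-T_q$ is injective, so it is invertible by the
Fredholm alternative. Since $T_{q+t\sigma}=T_q+tT_{\sigma}$,
the dependence on $t$ is smooth.

The solution is real-linear in $c$, which gives the form
$cu_q+\overline{c}v_q$ and the equalities in (\ref{eqn:uv}).
If $|u_q(x)|=|v_q(x)|$ at some point $x$, then the solution for some
$c \neq 0$ vanishes at $x$, which is impossible.
Hence the inequality $|v_q|<|u_q|$ extends from $\infty$ to
$\Chat$ by continuity.
\end{proof}

The next lemma is a version of Garabedian's duality \cite{Gar49}.

\begin{lem}
\label{thm:Schwarz}
Let $\rho \in \cQ_+$.
\begin{description}
\item{\rm (i)}
If $g \in \cW$, $g(\infty)=0$ and $|\dbar g| \leq \rho(1-|g|^2)$ a.e.,
then $|g'(\infty)| \leq \Gamma(\rho)$.
\item{\rm (ii)}
If $q \in \cQ$ and $|q| \leq \rho$, then $|\Gamma(q)| \leq \Gamma(\rho)$.
\item{\rm (iii)}
For every open set $U$,
$\gamma(U)=\sup\{\Gamma(\sigma) : \sigma \in \cQ_+,\ \supp \sigma \subset U\}$.
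\end{description}
\end{lem}
\begin{proof}
Write $u=u_{\rho}$ and $v=v_{\rho}$. By (\ref{eqn:uv}),
\begin{equation}
\Gamma(\rho)=(uv)'(\infty)=\int \dbar(uv) \, dm
=\int \rho(|u|^2+|v|^2) \, dm.
\label{eqn:energy}
\end{equation}
In the same way $g'(\infty)=\int \dbar(gu^2) \, dm$, and
\[
|\dbar(gu^2)|
\leq \rho \big\{ (1-|g|^2)|u|^2+2|g||u||v| \big\}
\leq \rho(|u|^2+|v|^2).
\]
This proves (i). The function $g:=v_q/u_q$ satisfies
$g'(\infty)=\Gamma(q)$ and $\dbar g=q\lambda_q/u_q^2$.
Hence $|\dbar g|=|q|(1-|g|^2)$, and (ii) follows from (i).

For (iii), note that $v_{\sigma}/u_{\sigma}$ is bounded by $1$ and holomorphic
outside $\supp \sigma$. So $\Gamma(\sigma) \leq \gamma(U)$
if $\supp \sigma \subset U$.
Conversely, let $f$ be holomorphic outside a compact set $K \subset U$, with
$|f| \leq 1$ and $f(\infty)=0$, and extend it by $0$ on $K$.
Let $0<s<1$ and $g:=sf_r$. For small $r$, the weight
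$\sigma:=|\dbar g|/(1-s^2)$ is supported in $U$.
Since $g=sf$ near $\infty$, part (i) gives
$s|f'(\infty)| \leq \Gamma(\sigma)$. Now let $s \to 1$.
\end{proof}

\section{Proofs}
\label{sec:proofs}
\subsection{Proof of Proposition \ref{thm:conditional}}

Abbreviate $W:=W_{\rho}$ and $V:=W_{\rho^a}$. For $c \in \C$, put
\[
B(x):=(x-a) W(x)c-(x-z) W_{\rho^{a,z}}(x)c.
\]
If $\dbar Y=q\overline{Y}$ and $h$ is a nonzero polynomial, then
$\dbar(hY)=q(h/\overline{h})\overline{hY}$ a.e.
Hence both terms of $B$ solve $\dbar Y=\rho^a \overline{Y}$ in $\C$.
Near $\infty$ we have
\[
W_q(x)c=c+\{c\,u_q'(\infty)+\overline{c}\,\Gamma(q)\}/x+O(|x|^{-2}).
\]
So $B$ is holomorphic at $\infty$, with
\begin{equation}
B(\infty)=\{z-a+u_{\rho}'(\infty)-u_{\rho^{a,z}}'(\infty)\} c
+\{\Gamma(\rho)-\Gamma(\rho^{a,z})\} \overline{c}.
\label{eqn:Binfty}
\end{equation}
By the uniqueness in Lemma \ref{thm:existence}, $B(x)=V(x)B(\infty)$.
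Setting $x=z$, we find that
\begin{equation}
B(\infty)=J(z)c, \qquad J(z):=V(z)^{-1}(z-a)W(z).
\label{eqn:J}
\end{equation}
Therefore
$(x-a)^{-1}B(x)=(x-a)^{-1}V(x)J(z)c=G_{\rho}(x,a)G_{\rho}(z,a)^{-1}W(z)c$.
By the definition of $B$, this is (\ref{eqn:conditional}).

\subsection{Proof of Proposition \ref{thm:variation}}

We keep the notation above and write $u=u_{\rho}$, $v=v_{\rho}$.
A dot denotes the derivative at $t=0$ along the weights $\rho+t\sigma$.
Differentiating the integral equation in the proof of
Lemma \ref{thm:existence}, we see that $\dot{u}, \dot{v} \in \cW$
vanish at $\infty$ and satisfy
\[
\dbar \dot{u}=\rho \overline{\dot{v}}+\sigma \overline{v},
\qquad
\dbar \dot{v}=\rho \overline{\dot{u}}+\sigma \overline{u}.
\]
It follows that $\dot{\Gamma}=\dot{v}'(\infty)=(u\dot{v}-v\dot{u})'(\infty)$ and
\[
\dbar(u\dot{v}-v\dot{u})
=\sigma \lambda_{\rho}
+\rho(\overline{v}\dot{v}-v\overline{\dot{v}})
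+\rho(u\overline{\dot{u}}-\overline{u}\dot{u}).
\]
The last two terms are purely imaginary, and $\dot{\Gamma}$ is real by
(\ref{eqn:energy}). Integration gives (\ref{eqn:first}).

For (\ref{eqn:second}) we use the nondegenerate real bilinear form
$\langle c,e \rangle:=\Im(ce)$ on $\C$.
Let $\kappa$ denote complex conjugation.
If $Lc=\ell_1 c+\ell_2 \overline{c}$, then the adjoint of $L$ for this form is
$L^{\dagger}e=\ell_1 e-\overline{\ell_2}\,\overline{e}$.
For invertible $L$ we thus have
\begin{equation}
L^{\dagger}\kappa=(\det L) \, \kappa L^{-1},
\qquad
\tr(\kappa L)=2 \Re \ell_2.
\label{eqn:linear}
\end{equation}

Put $L(x):=(x-a)^{-1}V(x)$. Fix $e \in \C$, and let
$X(x):=V(x)e$ and $X_0(x):=L(x)e$.
Suppose that $Y \in \cW$ satisfies $\dbar Y=\rho \overline{Y}+y$. Then
\[
\frac{\dbar(YX)}{x-a}
=yX_0+\rho(\overline{Y}X_0+Y\overline{X_0}),
\]
and the last term is real.
Evaluate the identity $YX=Y(\infty)e+\cC(\dbar(YX))$ at $a$ and
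take imaginary parts. The result is
\begin{equation}
\langle Y(a),V(a)e \rangle
=\langle Y(\infty),e \rangle
-\int \langle y(z),L(z)e \rangle \, m(dz).
\label{eqn:reciprocity}
\end{equation}
The integral converges absolutely because $\|L(z)\|=O(1/|z-a|)$.

The choice $Y=Wc$, $y=0$ in (\ref{eqn:reciprocity}) shows that
$V(a)^{\dagger}=W(a)^{-1}$.
The choice $Y=\dot{W}c$, $y=\sigma \kappa Wc$ then gives
\[
W(a)^{-1}\dot{W}(a)=-\int \sigma(z) L(z)^{\dagger} \kappa W(z) \, m(dz).
\]
The trace of the left-hand side is the derivative of $\log \lambda(a)$.
By (\ref{eqn:linear}) and (\ref{eqn:J}),
\[
L(z)^{\dagger}\kappa W(z)
=(\det L(z)) \, \kappa L(z)^{-1}W(z)
=\frac{\lambda_{\rho^a}(z)}{|z-a|^2} \, \kappa J(z).
\]
By (\ref{eqn:Binfty}) and (\ref{eqn:linear}),
$\tr(\kappa J(z))=2\Re[\Gamma(\rho)-\Gamma(\rho^{a,z})]$.
This proves the equality in (\ref{eqn:second}).
Since $|\rho^{a,z}|=\rho$, the inequality follows from
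Lemma \ref{thm:Schwarz} (ii).

\subsection{An auxiliary inequality on Borel sets}

Proposition \ref{thm:variation} enters the rest of the proof
only through the next lemma.

\begin{lem}
\label{thm:gamma}
For Borel sets $E$ and $F$,
$\gamma(E \cup F)+\gamma(E \cap F) \leq \gamma(E)+\gamma(F)$.
Moreover, $\gamma$ is continuous along increasing sequences of Borel sets.
\end{lem}
\begin{proof}
Let $\rho, \sigma, \tau \in \cQ_+$.
By (\ref{eqn:second}), $\lambda_{\rho+\tau+t\sigma} \leq \lambda_{\rho+t\sigma}$
for $t \geq 0$. Integrating (\ref{eqn:first}) over $t \in [0,1]$, we obtain
\begin{equation}
\Gamma(\rho+\sigma+\tau)+\Gamma(\rho)
\leq \Gamma(\rho+\sigma)+\Gamma(\rho+\tau).
\label{eqn:submodular}
\end{equation}
Let $U_1, U_2$ be open, and let $\rho, \eta \in \cQ_+$ be supported in
$U_1 \cap U_2$ and $U_1 \cup U_2$, respectively.
Using a partition of unity, write $\eta=\sigma+\tau$ with
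$\sigma, \tau \in \cQ_+$, $\supp \sigma \subset U_1$ and
$\supp \tau \subset U_2$.
By (\ref{eqn:submodular}) and Lemma \ref{thm:Schwarz} (ii), (iii),
\[
\Gamma(\eta)+\Gamma(\rho)
\leq \Gamma(\rho+\sigma+\tau)+\Gamma(\rho)
\leq \gamma(U_1)+\gamma(U_2).
\]
Taking suprema gives the asserted inequality for open sets.
It therefore holds for $\gamma^*$ on all sets.
A normal family argument shows that $\gamma^*=\gamma$ on compact sets.
Hence Theorem \ref{thm:Choquet} applies to $I=\gamma$
and gives both assertions.
\end{proof}

\subsection{Local estimates for Cauchy transforms}
\label{sec:local}

Let $\psi=c+\cC\nu \in \cP$. For $x \in \C$ and $r>0$, define
\[
M(x,r):=\frac{1}{r^2}\int_{D(x,r)}|\psi| \, dm,
\qquad
P(x,r):=\int \min\Big\{1,\frac{r^3}{|x-\zeta|^3}\Big\} \, |\nu|(d\zeta),
\]
and
\[
\Omega_r:=\{|\psi_r|<2r|\partial \psi_r|\},
\qquad
Q_r(x):=\frac{P(x,r)}{r^2}+|\partial \psi_r(x)| \, \mathbf{1}_{\Omega_r}(x).
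\]
Here $\partial:=\partial/\partial z$.
The \textit{zero set} of $\psi$ is defined as
\begin{equation}
Z(\psi):=\Big\{x \in \C : \liminf_{r \to 0} M(x,r)=0 \Big\}.
\label{eqn:Z}
\end{equation}
Its complement is the union of the closed sets
\begin{equation}
F_n:=\{x : M(x,r) \geq 1/n \text{ for all } r \in (0,1/n]\},
\quad n \in \N.
\label{eqn:Fn}
\end{equation}

In general $\partial \psi_r$ is not bounded in $L^1_{\rm loc}$ as $r \to 0$.
The following lemma shows that its restriction to $\Omega_r$ is.

\begin{lem}
\label{thm:Q}
For every nonnegative $\chi \in C_c^{\infty}(\C)$,
\[
\limsup_{r \to 0} \int \chi Q_r \, dm \lesssim \int \chi \, d|\nu|.
\]
\end{lem}
\begin{proof}
Since $\int \min\{1,|x|^{-3}\} \, m(dx)=3$, we have
\begin{equation}
\lim_{r \to 0} r^{-2}\int \chi(x) P(x,r) \, m(dx)=3\int \chi \, d|\nu|.
\label{eqn:Plimit}
\end{equation}
Put $g:=\psi_r$. As $\dbar g$ is the mollification of $\nu$,
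\begin{equation}
|\dbar g(x)|+r|\partial \dbar g(x)| \lesssim r^{-2}P(x,r).
\label{eqn:dbarg}
\end{equation}
For $\varepsilon>0$, the smooth function $w:=(|g|^2+\varepsilon^2)^{1/2}$
satisfies
\begin{align*}
\partial \dbar w
&=\frac{|\partial g|^2+|\dbar g|^2+2\Re(\overline{g}\,\partial \dbar g)}{2w}
-\frac{|\overline{g}\,\partial g+g\,\overline{\dbar g}|^2}{4w^3}
\\
&\geq \frac{(|\partial g|-|\dbar g|)^2}{4w}-|\partial \dbar g|.
\end{align*}
Multiply by $\chi$, integrate by parts, and let $\varepsilon \to 0$.
At a point of $\Omega_r$ where $|\partial g| \geq 2|\dbar g|$,
the last fraction increases to a limit which is at least
$|\partial g|/(32r)$. At the other points of $\Omega_r$ we have
$|\partial g|<2|\dbar g|$. By monotone convergence,
\[
\int_{\Omega_r} \chi |\partial g| \, dm
\leq \int \chi \big(2|\dbar g|+32r|\partial \dbar g| \big) \, dm
+32 r \int |g| \, |\partial \dbar \chi| \, dm.
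\]
The last term tends to $0$ with $r$, because $\psi_r \to \psi$ in
$L^1_{\rm loc}$. The lemma now follows from (\ref{eqn:Plimit})
and (\ref{eqn:dbarg}).
\end{proof}

Let $E$ be a bounded set. By the maximum principle, the functions
in $\cA(E)$ attain their norms on any closed disk containing $E$.
The Hahn--Banach and Riesz theorems then give a measure $\nu$ with
compact support such that
\begin{equation}
\|\nu\|=\alpha(E),
\qquad
\int f \, d\nu=f'(\infty), \quad f \in \cA(E).
\label{eqn:dual}
\end{equation}
We call $\psi=1+\cC\nu$ a \textit{dual function} of $E$.
Part (i) of the next lemma uses Theorem \ref{thm:Tolsa} (ii)
in the manner of Aleman, Richter and Sundberg \cite{ARS09}.

\begin{lem}
\label{thm:local}
Let $x \in \C$, $r>0$ and $D:=D(x,r)$.
\begin{description}
\item{\rm (i)}
For every $\psi \in \cP$, \,
$M(x,r) \, \gamma(Z(\psi) \cap D) \lesssim r^2 Q_r(x)$.
\item{\rm (ii)}
If $\psi$ is a dual function of $E$, then \,
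$M(x,r) \, \alpha(E \cap D) \lesssim r^2 Q_r(x)$.
\end{description}
\end{lem}
\begin{proof}
Let $b$ be the capacity appearing in (i) or (ii), so that $b \leq r$. Put
\[
P:=P(x,r), \qquad t:=|\psi_r(x)|-r|\partial \psi_r(x)|.
\]
Let $\nu_0$ be the restriction of $\nu$ to $D(x,2r)$, and write
$\psi=H+\cC\nu_0$. Then $\|\nu_0\| \leq 8P$, and $H$ is holomorphic
in $D(x,2r)$ with $|H''| \lesssim P/r^3$ on $D$.
By (\ref{eqn:mollified}) and the bounds on $k_r$,
\[
|H(x)-\psi_r(x)|+r|H'(x)-\partial \psi_r(x)| \lesssim P/r.
\]
Hence there is an absolute constant $C_1$ such that
\begin{equation}
|H(y)-\psi_r(x)-(y-x)\partial \psi_r(x)| \leq C_1 P/r,
\quad y \in D.
\label{eqn:Taylor}
\end{equation}
It follows that
$M(x,r) \lesssim |\psi_r(x)|+r|\partial \psi_r(x)|+P/r$.
The sum of the first two terms is at most $3t$ if $x \notin \Omega_r$,
and at most $3r|\partial \psi_r(x)|$ if $x \in \Omega_r$.
Since $b \leq r$, it is enough in both cases to prove that
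\begin{equation}
bt \lesssim P.
\label{eqn:bt}
\end{equation}

(i) If $t \leq 2C_1P/r$, then (\ref{eqn:bt}) follows from $b \leq r$.
Otherwise (\ref{eqn:Taylor}) gives $|H|>t/2$ on $D$.
Let $y \in Z(\psi) \cap D$. Then $\psi_s(y) \to 0$ along some sequence
$s \to 0$, while $\psi_s(y)=H(y)+(\cC\nu_0)_s(y)$ for $s<r$.
By (\ref{eqn:mollified}), $\cC_*\nu_0(y) \geq |H(y)|>t/2$.
Theorem \ref{thm:Tolsa} (ii) now gives $b \lesssim \|\nu_0\|/t$,
which implies (\ref{eqn:bt}).

(ii) Let $f \in \cA(E \cap D)$ with $\|f\|_{\infty} \leq 1$ and $f(\infty)=0$.
Outside $D$ we have $f(\zeta)=\sum_{j \geq 1}a_j(\zeta-x)^{-j}$, with
$|a_j| \leq r^j$. The function $(\zeta-x)f(\zeta)$ also belongs to
$\cA(E \cap D)$. It is bounded by $r$ and its derivative at $\infty$
is $a_2$, so $|a_2| \leq rb$.
Treating the cases $|\zeta-x|<2r$ and $|\zeta-x| \geq 2r$ separately,
we find that
\[
|f(\zeta)+a_1k_r(x-\zeta)+a_2(\partial k_r)(x-\zeta)|
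\lesssim \min\{1,r^3/|x-\zeta|^3\}.
\]
Integrate against $\nu$.
We have $\int f \, d\nu=a_1$ by (\ref{eqn:dual}), and
$\int k_r(x-\zeta) \, \nu(d\zeta)=\psi_r(x)-1$. Hence
$|a_1\psi_r(x)+a_2\partial \psi_r(x)| \leq CP$, and so
\[
|a_1| \, |\psi_r(x)| \leq rb \, |\partial \psi_r(x)|+CP.
\]
The supremum of $|a_1|$ over all such $f$ is $b$.
This proves (\ref{eqn:bt}).
\end{proof}

The absolute constants in these estimates disappear at the next step.

\begin{prop}
\label{thm:zero_set}
If $\psi=1+\cC\nu \in \cP$, then $\gamma(Z(\psi)) \leq \|\nu\|$.
\end{prop}
\begin{proof}
Let $K \subset Z(\psi)$ be compact.
Let $f$ be holomorphic on $\Chat \setminus K$ with $|f| \leq 1$ and
$f(\infty)=0$, and extend it by $0$ on $K$.
Since $|\psi_r(x)| \lesssim M(x,r)$, it follows from (\ref{eqn:dbarg}),
Lemma \ref{thm:localization} and Lemma \ref{thm:local} (i) that
\[
|\dbar(f_r\psi_r)| \leq |\dbar \psi_r|+|\psi_r| \, |\dbar f_r| \lesssim Q_r.
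\]
Moreover, $f_r\psi_r \to f\psi$ in $L^1_{\rm loc}$ as $r \to 0$.
Let $\theta \in C_c^{\infty}(\C)$. We apply Lemma \ref{thm:Q} with
$\chi \geq |\theta|$ and take the infimum over $\chi$, to obtain
\[
\Big| \int f\psi \, \dbar \theta \, dm \Big|
\leq C_2 \int |\theta| \, d|\nu|
\]
with an absolute constant $C_2$. Thus
\begin{equation}
f\psi \in \cP
\quad \text{and} \quad
|\dbar(f\psi)| \leq C_2 |\dbar \psi|
\quad \text{as measures}.
\label{eqn:domination}
\end{equation}
The value $\psi(\infty)$ played no role in this argument.
So (\ref{eqn:domination}) holds for every element of $\cP$ whose zero set
contains $K$, and also with $f^n$ in place of $f$.

In particular, $\dbar(f^n\psi)=h_n\nu$ with $|h_n| \leq C_2$ for $n \in \N$.
For $w \in \C$, the function $(f-w)\psi$ belongs to $\cP$, its
$\dbar$-derivative is $(h_1-w)\nu$, and by (\ref{eqn:Z}) its zero set
contains $K$. Applying (\ref{eqn:domination}) to this function
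and to $f^n$, we get
\[
|h_{n+1}-wh_n| \leq C_2|h_1-w| \qquad |\nu|\text{-a.e.}
\]
Outside a single $|\nu|$-null set this holds for all $n$ and for all $w$
in a countable dense set, hence for all $w \in \C$.
Choosing $w=h_1(x)$ gives $h_{n+1}(x)=h_1(x)h_n(x)$.
Therefore $|h_1|^n=|h_n| \leq C_2$ for every $n$, and so
$|h_1| \leq 1$ $|\nu|$-a.e. Finally,
\[
|f'(\infty)|=|(f\psi)'(\infty)|=\Big|\int h_1 \, d\nu \Big| \leq \|\nu\|.
\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
\label{sec:proof_structure}

Throughout this section, $\chi \in C_c^{\infty}(\C)$ is nonnegative and
equal to $1$ on a neighborhood of the closure of $E$.

\subsubsection{Proof of Theorem \ref{thm:structure} (i)}

It suffices to show that $\alpha(E) \leq \alpha(E \setminus N)$.
Let $\psi=1+\cC\nu$ be a dual function of $E \setminus N$.
Let $f \in \cA(E)$ with $\|f\|_{\infty} \leq 1$ and $f(\infty)=0$. Then
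\[
f'(\infty)=(f_r\psi_r)'(\infty)
=\int f_r \, \dbar \psi_r \, dm+\int \psi_r \, \dbar f_r \, dm.
\]
The first integral has modulus at most $\|\nu\|=\alpha(E \setminus N)$.
By Theorem \ref{thm:Tolsa} (iii),
$\alpha(E \cap D) \lesssim \alpha((E \setminus N) \cap D)$ for every disk $D$.
Hence Lemma \ref{thm:localization} and Lemma \ref{thm:local} (ii) give,
for small $r$,
\[
\int |\psi_r \, \dbar f_r| \, dm \lesssim \omega_f(r) \int \chi Q_r \, dm.
\]
The right-hand side tends to $0$ by Lemma \ref{thm:Q}.
Thus $|f'(\infty)| \leq \alpha(E \setminus N)$, as required.

\subsubsection{Proof of Theorem \ref{thm:structure} (ii)}

Let $\psi=1+\cC\nu$ be a dual function of $E$, and put
\[
N_E:=E \setminus Z(\psi)=\bigcup_{n \in \N}(E \cap F_n)
\]
with $F_n$ as in (\ref{eqn:Fn}).
By Proposition \ref{thm:zero_set},
$\gamma(E \setminus N_E) \leq \|\nu\|=\alpha(E)$.
In view of part (i) and Theorem \ref{thm:Tolsa} (iii), it remains to show
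that $\alpha(E \cap F_n)=0$ for each $n$.

Let $f \in \cA(E \cap F_n)$ and $r \leq 1/n$.
If $\dbar f_r(x) \neq 0$, then $D(x,r)$ contains a point $y$ of $E \cap F_n$.
In that case $M(x,2r) \geq M(y,r)/4 \geq 1/(4n)$.
By Lemma \ref{thm:localization} and Lemma \ref{thm:local} (ii),
\[
|\dbar f_r(x)|
\lesssim n r^{-2}\omega_f(r) M(x,2r) \, \alpha(E \cap D(x,2r))
\lesssim n \, \omega_f(r) Q_{2r}(x).
\]
Consequently, for small $r$,
\[
|f'(\infty)|=\Big|\int \dbar f_r \, dm \Big|
\lesssim n \, \omega_f(r) \int \chi Q_{2r} \, dm.
\]
Letting $r \to 0$ and using Lemma \ref{thm:Q}, we conclude that
$f'(\infty)=0$.

\subsubsection{Proof of Theorem \ref{thm:structure} (iii)}

\begin{lem}
\label{thm:null}
Let $N$ be a bounded Borel set with $\alpha(N)=0$. Then there is a
countable union $R$ of rectifiable curves such that
$\gamma(N \setminus R)=0$.
\end{lem}
\begin{proof}
Fix a closed disk $\Delta \supset N$. Let $\cM_0$ be the set of finite positive
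measures $\mu$ on $\Delta$ with $|\cC\mu| \leq 1$ $m$-a.e.
Testing $\dbar \cC\mu=\mu$ against a cutoff function gives
$\mu(D(x,r)) \lesssim r$. In particular, $\mu$ is absolutely continuous
with respect to $\cH^1$.
The condition on $\cC\mu$ is equivalent to
$|\int \cC h \, d\mu| \leq \int |h| \, dm$ for all $h \in \cQ$.
Hence $\cM_0$ is compact and metrizable in the weak topology of measures,
and it is closed under averaging. Put
\[
\cM:=\{\mu \in \cM_0 : \mu(\Delta \setminus N)=0\}.
\]
This is a Borel subset of $\cM_0$.

We first show that each $\mu \in \cM$ is carried by countably many
rectifiable curves. The Cauchy integral of $\mu$ truncated at $\varepsilon$
differs from $(\cC\mu)_{\varepsilon}$ by a bounded quantity, because of
the linear growth. So $\cC_*\mu$ is bounded, and $c^2(\mu)<\infty$ by
Theorem \ref{thm:curvature} (i).
Suppose that $N \cap \{\Theta^*_{\mu}=0\}$ contains a compact set $K$
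with $\mu(K)>0$. Then Theorem \ref{thm:Tolsa} (iv), applied to $\mu|_K$,
gives $\alpha(N)>0$, a contradiction.
Hence $\mu$ is carried by $S:=\{\Theta^*_{\mu}>0\}$, on which
$\cH^1$ is $\sigma$-finite by the usual covering argument.
Write $\mu=h \, \cH^1|_S$.
For $n \in \N$, the restriction of $\cH^1$ to $S \cap \{h \geq 1/n\}$ is at most
$n\mu$, so Theorem \ref{thm:curvature} (ii) applies to this set.
This proves the claim.

Next we show that $\cM$ is separable in the total variation norm.
Suppose it is not. Then there are $\varepsilon>0$ and an uncountable set
$\cS \subset \cM$ whose elements are at mutual distances greater than
$\varepsilon$. Being Borel, $\cM$ carries a Polish topology finer
than the weak topology \cite[Theorem 13.1]{Kec95}.
Fix a complete metric for it.
After discarding countably many elements, we may assume that
$\cS$ has no isolated point in this topology.
The relation $\|\mu-\mu'\|>\varepsilon$ is open, since the norm is
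weakly lower semicontinuous.
We can therefore choose inductively, for each finite binary word $s$,
an open set $O_s$ meeting $\cS$ with the following properties:
its diameter is at most $2^{-|s|}$, it contains the closures of
$O_{s0}$ and $O_{s1}$, and $\|\mu-\mu'\|>\varepsilon$ for all
$(\mu,\mu') \in O_{s0} \times O_{s1}$.
This produces a continuous map $\xi \mapsto \mu_{\xi}$ from $\{0,1\}^{\N}$
to $\cM$ such that
\begin{equation}
\|\mu_{\xi}-\mu_{\xi'}\|>\varepsilon, \qquad \xi \neq \xi'.
\label{eqn:separated}
\end{equation}
The average of the $\mu_{\xi}$ under the fair coin-tossing measure
belongs to $\cM$. By the first step, it is carried by a countable union $R_0$
of rectifiable curves.
Then almost every $\mu_{\xi}$ is carried by $R_0$, and so belongs to the
separable space $L^1(\cH^1|_{R_0})$.
This contradicts (\ref{eqn:separated}).

Now take a countable norm-dense subset of $\cM$ and a countable union $R$
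of rectifiable curves which carries all of its elements.
Then $R$ carries every $\mu \in \cM$.
By Theorem \ref{thm:Tolsa} (i), $\gamma(N \setminus R)=0$.
\end{proof}

The $r$-neighborhood of a rectifiable curve $K$ has area $O(r)$.
For $f \in \cA(K)$, Lemma \ref{thm:localization} therefore gives
$|f'(\infty)| \leq \int|\dbar f_r| \, dm=O(\omega_f(r))$.
Hence $\alpha(K)=0$.
By Theorem \ref{thm:Tolsa} (iii) and part (i),
$\alpha(E) \leq \gamma(E \setminus R)$ for every countable union $R$
of rectifiable curves.
For the set $R$ which Lemma \ref{thm:null} associates with $N_E$,
Lemma \ref{thm:gamma} and part (ii) give
\[
\gamma(E \setminus R)
\leq \gamma(E \setminus N_E)+\gamma(N_E \setminus R)=\alpha(E).
\]
This proves (\ref{eqn:structure}).

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{thm:unrect}}
\label{sec:proof_main}

Both capacities are suprema over compact subsets.
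We may therefore assume that all the sets lie in a fixed disk.

Put $N:=N_E \cup N_F$. By Theorem \ref{thm:Tolsa} (iii), $\alpha(N)=0$.
We apply in turn Theorem \ref{thm:structure} (i), Lemma \ref{thm:gamma} and
Theorem \ref{thm:structure} (ii), and obtain
\begin{align*}
\alpha(E \cup F)+\alpha(E \cap F)
&\leq \gamma((E \cup F) \setminus N)+\gamma((E \cap F) \setminus N)
\\
&\leq \gamma(E \setminus N)+\gamma(F \setminus N)
\leq \alpha(E)+\alpha(F).
\end{align*}
This is Theorem \ref{thm:main} (i).
For (ii), put $N:=\bigcup_j N_{E_j}$. The same three results give
\[
\alpha\Big(\bigcup_j E_j\Big)
\leq \gamma\Big(\bigcup_j (E_j \setminus N)\Big)
=\lim_{j \to \infty} \gamma(E_j \setminus N)
\leq \lim_{j \to \infty} \alpha(E_j),
\]
and the opposite inequality holds by monotonicity.
Part (iii) follows from (i) and (ii).

For Corollary \ref{thm:unrect}, let $R$ attain the minimum in
(\ref{eqn:structure}). By assumption $\cH^1(E \cap R)=0$, so
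$\gamma(E \cap R)=0$ by Painlev\'e's theorem.
Lemma \ref{thm:gamma} then gives
$\gamma(E) \leq \gamma(E \setminus R)=\alpha(E) \leq \gamma(E)$.

\section{Concluding Remarks}
\label{sec:concluding}

Our proof uses Tolsa's estimates, which contain unspecified constants,
and yet it ends with the constant one. Three features account for this.
\begin{description}
\item{(i)}
The conditioning formula (\ref{eqn:conditional}) is exact, and it
preserves the modulus of the weight.
This fixes the sign of the second variation of $\Gamma$.
\item{(ii)}
For a continuous function $f$, the error terms carry the factor
$\omega_f(r)$, which tends to zero.
\item{(iii)}
For a bounded function $f$, the constant in (\ref{eqn:domination})
is the same for all powers of $f$, and so it can be replaced by one.
\end{description}

We close with three questions which the present arguments do not answer.
\begin{description}
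\item{(1)}
Is $\alpha(E \cup F)<\alpha(E)+\alpha(F)$ whenever $E$ and $F$ are compact
and both capacities are positive?
For $\gamma$, equality holds for disjoint compact subsets of a line,
but $\alpha$ vanishes on such sets.
\item{(2)}
One can interpolate between $\gamma$ and $\alpha$ by requiring continuity only
at the points of a prescribed closed set $J$.
Is the resulting capacity of $E$ equal to
$\min_R \gamma(E \setminus (R \cap J))$?
\item{(3)}
Can Theorem \ref{thm:Tolsa} (ii) and (iii) be derived from
(\ref{eqn:second})? These are the only parts of Tolsa's theory
on which Theorem \ref{thm:main} depends.
\end{description}

\end{document}
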